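\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\bits{\{0,1\}}
\newcommand\prob{\mathop{\mathrm{Prob}}\nolimits}
\newcommand\ex{\mathop{\mathbf{E}}\nolimits}
\newcommand\pe{\widetilde{\mathbf{E}}}
\newcommand\ttf{\mathsf{tt}}
\newcommand\val{\mathsf{val}}
\newcommand\nw{NW_{A,f}}

\title{On the proof complexity of circuit lower bounds\\
in cutting planes and sums of squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Feasible interpolation implies, under computational hardness assumptions, that
the cutting planes proof system cannot efficiently prove circuit lower bounds,
or that a string lies outside the range of a suitable Nisan--Wigderson generator.

We obtain both conclusions with no assumption. For every Boolean function $F$ in
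$k$ variables and $k^7\le s\le 2^k$, a cutting planes proof that $F$ has no
circuit of size $s$ needs $2^{\Omega(\sqrt s/k^3)}$ lines, however large its
coefficients are. There is also a polynomial time function whose Nisan--Wigderson
generator, stretching $n$ bits to $2^{n^{\delta}}$ bits, is hard for cutting planes.
These results come from a way of dividing a circuit between two parties that
makes the interpolation monotone.

By a different argument we show that sum-of-squares proofs of circuit lower
bounds need size $2^{\Omega(\sqrt s/k)}$, again for every $F$.
\end{abstract}

A {\bf proof complexity generator} is a map $g:\bits^n\rightarrow\bits^m$, $m>n$,
computed by a circuit. For $b\in\bits^m$ the equation $g(x)=b$ is expressed by a
set of clauses $\tau(g)_b$, which is unsatisfiable iff $b\notin Rng(g)$.
The generator is {\bf hard} for a propositional proof system $P$ if none of these
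sets has a short $P$-refutation. The notion is due to Alekhnovich, Ben-Sasson,
Razborov and Wigderson \cite{ABRW} and to Kraj\'{\i}\v{c}ek \cite{Kra-wphp};
see \cite{Kra-book} for the theory. Given such a generator, finding hard
tautologies for $P$ is easy: most strings $b$ lie outside the range, and every one
that does will serve.

Two generators have received most of the attention. The first is the
Nisan--Wigderson generator with exponentially many outputs. Razborov \cite{Raz15}
conjectured that it is hard for Extended Frege when based on a suitably hard
function. Kraj\'{\i}\v{c}ek \cite{Kra-find}, whose paper is our starting point,
used a version of this conjecture for all proof systems to study the complexity of
finding hard tautologies. The second is the truth-table generator, which maps a
circuit of size $s$ to the function it computes. Its formulas $\ttf(F,s)$ are
unsatisfiable iff $F$ has no circuit of size $s$. If they are hard for $P$ then $P$
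has no short proof of a circuit lower bound for any function, and in particular
none of $\mathrm{NP}\not\subseteq\mathrm{P/poly}$.

Unconditional lower bounds for $\ttf(F,s)$ are known for resolution \cite{Raz04},
for resolution over narrow DNFs \cite{Raz15} and for polynomial calculus
\cite{Raz98,Raz15}; see \cite{GGRT} for recent related work. The first of these
bounds were derived from the weak pigeonhole principle. That route is closed
for systems which can count, of which the two best studied are cutting planes (CP)
and sums of squares (SoS). For CP the known results are conditional.
The argument of Razborov \cite{Raz95} and Kraj\'{\i}\v{c}ek \cite{Kra-int}, with
Pudl\'ak's interpolation theorem \cite{Pud}, turns a short refutation of
$\ttf(F,s)$ into an attack on pseudorandom functions. Pich \cite{Pich} proved
Razborov's conjecture for systems with feasible interpolation, and there the
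hardness of the base function is a hypothesis. Khaniki, Pich and Sokolov
\cite[Sec.~1.3]{KPS} record the hardness of $\ttf(F,s)$ for CP as an open problem.
For SoS, Austrin and Risse \cite{AR} proved degree lower bounds for all functions
$F$, but size lower bounds only for some.

\bigskip

In this paper we settle both cases. Let $F$ be any function in $k$ variables and
$k^7\le s\le 2^k$. We prove that $\ttf(F,s)$ needs $2^{\Omega(\sqrt s/k^3)}$ lines in
CP (Theorem \ref{tt}) and size $2^{\Omega(\sqrt s/k)}$ in SoS (Theorem \ref{sos}).
Both bounds are super-polynomial in the size of the formula as soon as $s\ge k^9$.
We also prove that the Nisan--Wigderson generator based on a simple explicit
function is hard for CP, with parameters of the kind used in \cite{Kra-find}
(Theorem \ref{nw}).

The conditional proofs consider a circuit that is the exclusive or of two halves.
The resulting interpolant is a general circuit, and for those no lower bounds are
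available. We join the two halves by a multiplexer instead: one half computes an
address and the other a table. Because the output is prescribed by the formula,
the first half can determine all values inside the multiplexer on its own.
What remains is a monotone problem. It resembles Andreev's \cite{And,AB} problem of
separating graphs of polynomials from random sets, except that our sets must have
short descriptions and so are only boundedly independent.

The lower bound for this problem combines known techniques. These are the
approximation method \cite{Raz85} in the form based on robust sunflowers
\cite{Ros,CKR}, and the treatment of real thresholds from the lifting theorems of
\cite{GGKS,LMMPZ}. The idea of reading a monotone problem off a partition of the
atoms is from \cite{HP,FPPR}.

\bigskip

Section \ref{formulas} defines the formulas, and Sections \ref{cc} and \ref{pc}
supply what we need about circuits and about proofs. A probabilistic lemma in
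Section \ref{cover} leads to a general lower bound in Section \ref{general}, which is
applied to the two generators in Section \ref{cp}. Section \ref{squares} deals with
SoS and Section \ref{remarks} contains some remarks. The proofs use no earlier
lower bounds.

\section{The formulas $\tau$ and $\ttf$}
\label{formulas}

Throughout, $m=2^k$ and logarithms are binary. We identify $[m]=\{1,\dots,m\}$ with
$\bits^k$, so that a Boolean function in $k$ variables is the same thing as a string in
$\bits^m$. Gates have two inputs and may compute any of the sixteen binary operations,
including the two constant ones. The size of a circuit is the number of its gates.

Given a circuit for $g$, the formula $\tau(g)_b$ has an atom for each input and each
gate. Its clauses say that every gate is evaluated correctly and that the $i$-th
output equals $b_i$, for all $i\in[m]$.

The formula $\ttf(F,s)$ speaks about an unknown circuit with input nodes $1,\dots,k$ and
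gates $k+1,\dots,k+s$. For a gate $h$ and nodes $u<h$, atoms $\mathsf{left}_{h,u}$ and
$\mathsf{right}_{h,u}$ describe the wires entering $h$. Atoms $\mathsf{op}_{h,\alpha\beta}$,
for $\alpha,\beta\in\bits$, give the table of its operation. Atom $\val_{i,h}$ is the
value of node $h$ on input $i\in\bits^k$. The clauses express the following:
\begin{itemize}
\item for each gate $h$, exactly one $\mathsf{left}_{h,u}$ and exactly one
$\mathsf{right}_{h,u}$ is true;
\item $\val_{i,h}$ is the $h$-th bit of $i$, for $h\le k$;
\item if $\mathsf{left}_{h,u}$ and $\mathsf{right}_{h,u'}$ are true, $\val_{i,u}=\alpha$ and
$\val_{i,u'}=\beta$, then $\val_{i,h}=\mathsf{op}_{h,\alpha\beta}$;
\item $\val_{i,k+s}=F(i)$.
\end{itemize}
For $k\le s\le 2^k$ the formula has size $2^{O(k)}$. If it is unsatisfiable then it can be
refuted in size $2^{O(s\log s)}$ by going through all circuits.

\section{Computational complexity preliminaries}
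\label{cc}

The generators that we use against CP all have the following shape.

\begin{definition}\label{selector}
Let $K$ be a power of two, $2\le K\le m$. A {\bf $K$-selector} consists of finite
sets $X,Y$ of {\bf seeds} and of functions
\[
a_i:X\rightarrow[K]\quad\mbox{ and }\quad v_{i,j}:Y\rightarrow\bits
\qquad(i\in[m],\ j\in[K])
\]
such that
\begin{enumerate}
\item for a uniformly random $x\in X$, any $K$ of the values $a_i(x)$ are independent
and uniformly distributed;
\item for a uniformly random $y\in Y$, any $K$ of the values $v_{i,j}(y)$ are independent
and uniformly distributed.
\end{enumerate}
The $i$-th {\bf output} of the selector is $v_{i,a_i(x)}(y)$.
\end{definition}

We write $[\![\dots]\!]$ for the truth value of a condition. A circuit computes the $i$-th
output in {\bf selector form} if it consists of three parts. The {\bf left part}
does not read $y$ and computes the $K$ bits $[\![a_i(x)=j]\!]$. The {\bf right part}
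does not read $x$ and computes the $K$ bits $v_{i,j}(y)$. The {\bf top part} computes
\[
\bigvee_{j\in[K]}\big([\![a_i(x)=j]\!]\wedge v_{i,j}(y)\big)
\]
by $K$ gates $\wedge$ followed by gates $\vee$.

We need one algorithmic fact (see \cite[Chpts.~8--10]{GG}). Over any field, a
polynomial of degree less than $K$ can be evaluated at $K$ points by a straight-line
program with $O(K\log^3K)$ ring operations, whose inputs are the coefficients and the points.

\begin{lemma}\label{poly}
Let $K$ be a power of two, $2\le K\le m$. There is a $K$-selector, whose seeds are bit
strings, and a circuit of size $O(Kk^5)$ with the following property. When the bits
of $x$ and $y$ are stored in its constant gates, the circuit computes on each input
$i\in\bits^k$ the $i$-th output in selector form.
\end{lemma}

\begin{proof}
Identify a pair $(i,j)$ with the element of $GF(2^{2k})$ whose bits are those of $i$ and
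$j$, padded by zeros. Both seeds are polynomials of degree less than $K$ over this field.
Let $a_i(x)$ be given by the first $\log K$ bits of the value of $x$ at $(i,1)$, and let
$v_{i,j}(y)$ be the first bit of the value of $y$ at $(i,j)$. The values of a random such
polynomial at any $K$ points are independent and uniform, so this is a selector.

A field operation takes $O(k^2)$ gates. The left part evaluates $x$ at one point and
decodes the result. The right part evaluates $y$ at $K$ points, with $O(Kk^3)$ operations.
\end{proof}

Our second example is a {\bf Nisan--Wigderson generator} \cite{NW}. A family
$A=\{J_i\}_{i\in[m]}$ of $\ell$-element subsets of $[n]$ is a {\bf $(k,\ell)$-design} if any
two of its members share at most $k$ elements. Given $f:\bits^\ell\rightarrow\bits$,
the $i$-th bit of $\nw(z)$ is the value of $f$ on the bits of $z\in\bits^n$ indexed by $J_i$,
taken in increasing order. Call the design {\bf balanced} if for some $n'$ every $J_i$ has
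exactly $\ell/2$ elements in $[n']$.

The usual designs are balanced. For a power of two $q\ge k$ and $i\in\bits^k$, let $\pi_i$
be the polynomial over $GF(q)$ of degree less than $k$ whose coefficients are the bits of $i$. Put
\begin{equation}\label{design}
J_i\ :=\ \{(a,\pi_i(a))\ |\ a\in GF(q)\}\ \subseteq\ GF(q)\times GF(q)\ .
\end{equation}
We call $\{a\}\times GF(q)$ a {\bf column}, and order the points column by column.
Keeping any even number $\ell$ of the columns gives a balanced $(k,\ell)$-design.

We now fix the base function $f$. For an even $\ell\ge 8$ let $K$ be the largest power of
two with $K^3\le\ell$. In each half of $u\in\bits^\ell$ mark $K$ disjoint blocks of length
$K^2/2$. The parities of the first $\log K$ blocks in the first half spell a number
$j\in[K]$, and $f(u)$ is the parity of the $j$-th block in the second half. We compute $f$ by
the obvious circuit of size $O(\ell)$: it decodes $j$ from the first half, computes the $K$
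parities in the second half, and ends with a top part as above. The formula
$\tau(\nw)_b$ is built from $m$ copies of this circuit.

\begin{lemma}\label{nwsel}
Let $A$ be a balanced $(k,\ell)$-design with $\log\ell\le k\le\ell^{1/3}/4$. Then $\nw$ is
a $K$-selector, and each copy of the circuit for $f$ is in selector form.
\end{lemma}

\begin{proof}
Let $x$ be the first $n'$ bits of the seed and $y$ the rest. Let $a_i(x)$ be the number
$j$ computed in the $i$-th copy, and let $v_{i,j}(y)$ be the parity of the $j$-th block in
its second half. We have $K\le\ell\le m$ and $k\le K/2$.

Take any $K$ of the sets $J_i$. Each shares at most $(K-1)k<K^2/2$ elements with the
others. Hence each of its blocks contains an element that lies in no other block of
these $K$ sets. The parities of all these blocks are therefore independent and uniform.
\end{proof}

\section{Proof complexity preliminaries}
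\label{pc}

We use semantic versions of both proof systems. This only strengthens the lower bounds.

A {\bf CP refutation} of a set of clauses is a sequence of linear inequalities in its
atoms, with real coefficients. Each line must follow, over $0$-$1$ assignments, either from
one clause or from two earlier lines. The last line must be satisfied by no $0$-$1$
assignment. Refutations in the usual system \cite{CCT}, with addition, multiplication by
a positive constant and division with rounding, are of this form. We count only lines,
so the size of the coefficients plays no role.

A {\bf term} is a conjunction of literals, viewed as a function with values in $\bits$.
For a clause $C$ let $\overline C$ be the term that is its negation. An
{\bf SoS refutation} is an identity
\begin{equation}\label{soseq}
\sum_C h_C\cdot\overline C\ +\ \sum_\nu g_\nu^2\ =\ -1
\end{equation}
valid for all $0$-$1$ assignments, in which $C$ ranges over the clauses and all $h_C$ and
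$g_\nu$ are real linear combinations of terms. Its {\bf size} is the number of distinct
terms used in these combinations. A refutation in the usual system, with Boolean axioms
and with separate variables for negative literals, gives such an identity whose size is
at most its number of monomials.

\section{A covering lemma}
\label{cover}

For a fully random set $H$ the next statement is a weak form of known results on spread
families \cite{Ros,ALWZ}. We need it under limited independence, and give a direct proof.

\begin{lemma}\label{covering}
Let $w,p\ge1$ be integers and let $U$ be a finite set. Let $H$ be a random subset of $U$ such
that the events $e\in H$, for $e\in U$, have probability $1/2$ and any $2wp$ of them are
independent. Let $\mathcal T$ be a family of subsets of $U$ of size at most $w$. Assume that it
carries a probability distribution such that
\[
\prob_{T\in\mathcal T}[R\subseteq T]\ \le\ (8wp)^{-|R|}\qquad\mbox{for all } R\subseteq U\ .
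\]
Then with probability at least $1-2^{-p}$ the set $H$ includes a member of $\mathcal T$.
\end{lemma}

\begin{proof}
Colour the elements of $U$ by $p$ colours, uniformly at random and independently of $H$.
Let $H_c$ be the set of elements of $H$ with colour $c$, and put
\[
Z_c\ :=\ \ex_T\big[\,(2p)^{|T|}\cdot[\![T\subseteq H_c]\!]\,\big]\ .
\]
A set $R$ of size at most $2w$ is included in $H_c$ with probability $(2p)^{-|R|}$.
Hence $\ex Z_c=1$ and, with $T,T'$ drawn independently,
\[
\ex Z_c^2\ =\ \ex_{T,T'}(2p)^{|T\cap T'|}
\ \le\ \ex_T\sum_{R\subseteq T}(2p)^{|R|}\prob_{T'}[R\subseteq T']
\ \le\ \Big(1+\frac1{4w}\Big)^w\ <\ \frac32\ .
\]
So $\ex(1-Z_c)^2<1/2$, and we can fix a colouring with $\sum_c\ex_H(1-Z_c)^2\le p/2$.

The product $\Pi:=\prod_c(1-Z_c)^2$ is a polynomial of degree at most $2wp$ in the bits
$[\![e\in H]\!]$. Its expectation, and that of each factor, is therefore the same as if these
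bits were fully independent. Different factors involve disjoint sets of bits. By the
inequality between the arithmetic and geometric means,
\[
\ex_H\Pi\ =\ \prod_c\ex_H(1-Z_c)^2\ \le\ 2^{-p}\ .
\]
Finally $\Pi\ge0$, and $\Pi=1$ whenever $H$ includes no member of $\mathcal T$.
\end{proof}

\section{The hardness of selectors}
\label{general}

Fix a $K$-selector and an arbitrary string $b\in\bits^m$. Call the elements of
$[m]\times[K]$ {\bf cells}, and attach to the seeds the sets of cells
\[
G_x:=\{(i,a_i(x))\ |\ i\in[m]\}\qquad\mbox{and}\qquad
H_y:=\{(i,j)\ |\ v_{i,j}(y)=b_i\}\ .
\]
The selector outputs $b$ iff $G_x\subseteq H_y$. By Definition \ref{selector}, every set $S$ of
at most $K$ cells satisfies
\begin{equation}\label{spread}
\prob_x[S\subseteq G_x]\le K^{-|S|}\qquad\mbox{and}\qquad
\prob_y[S\subseteq H_y]=2^{-|S|}\ .
\end{equation}
Moreover, any $K$ of the events $e\in H_y$ are independent. None of this depends on $b$.

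\begin{definition}\label{fits}
A set of clauses {\bf fits} the selector and $b$ if each of its atoms can be assigned a
Boolean function of $x$ alone or of $y$ alone so that the following holds. For every clause
$C$ there is a cell $e_C$ such that $C$ is false at $(x,y)$ only if $e_C\in G_x\setminus H_y$.
\end{definition}

\begin{theorem}\label{main}
Assume that a set of clauses fits a $K$-selector and a string $b$. Let $r\ge1$ be an integer
with $160kr^2\le K$. Then every CP refutation of the set has at least $2^r$ lines.
\end{theorem}

\begin{proof}
Put $p:=5kr$, so that
\begin{equation}\label{par}
16rp\ \le\ K/2\ .
\end{equation}
In particular $3r\le K$ and $4rp\le K$. Suppose that a refutation has $L<2^r$ lines. Under the
assignment from Definition \ref{fits}, every line takes the form $\varphi(x)+\psi(y)\ge0$ for some
real functions $\varphi$ and $\psi$.

We shall define sets $X=X_0\supseteq\dots\supseteq X_L$ and $Y=Y_0\supseteq\dots\supseteq Y_L$,
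and sets of cells $S_t(x)$ for $x\in X_t$, such that for $t=1,\dots,L$:
\begin{enumerate}
\item[(a)] $\prob(X_{t-1}\setminus X_t)\le2^{-r}$ and $\prob(Y_{t-1}\setminus Y_t)\le2^{-2r}$;
\item[(b)] $S_t(x)\subseteq G_x$ and $|S_t(x)|\le r$;
\item[(c)] if $x\in X_t$, $y\in Y_t$ and $S_t(x)\subseteq H_y$, then line $t$ holds at $(x,y)$.
\end{enumerate}
Probabilities always refer to the uniform distributions on the whole of $X$ and $Y$.

This will give a contradiction. By (a) there is some $x\in X_L$, and
$\prob(Y\setminus Y_L)<2^{-r}$. By (b) and (\ref{spread}) we have $S_L(x)\subseteq H_y$ with
probability at least $2^{-r}$, and hence for some $y\in Y_L$. By (c) the last line holds at
$(x,y)$, which is impossible.

\medskip

If line $t$ follows from a clause $C$, put $X_t:=X_{t-1}$, $Y_t:=Y_{t-1}$ and
$S_t(x):=\{e_C\}\cap G_x$. If $S_t(x)\subseteq H_y$ then $e_C\notin G_x\setminus H_y$, and so $C$
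is true at $(x,y)$.

Now let line $t$ be $\varphi(x)+\psi(y)\ge0$, inferred from lines $t',t''<t$. For
$x\in X_{t-1}$ put
\[
T(x)\ :=\ S_{t'}(x)\cup S_{t''}(x)\ .
\]
This is a subset of $G_x$ of size at most $2r$. For a real $\theta$, call $y\in Y$
{\bf $\theta$-bad} if there is no $x'\in X_{t-1}$ with $\varphi(x')\le\theta$ and
$T(x')\subseteq H_y$. The set of $\theta$-bad seeds shrinks as $\theta$ grows.

\medskip
\noindent
{\bf Claim 1:} {\em If $y\in Y_{t-1}$ is not $\varphi(x)$-bad then line $t$ holds at $(x,y)$.}

\medskip
Take $x'\in X_{t-1}$ with $\varphi(x')\le\varphi(x)$ and $T(x')\subseteq H_y$. By (c) both
premises hold at $(x',y)$. Hence $\varphi(x)+\psi(y)\ge\varphi(x')+\psi(y)\ge0$, which proves the claim.

\medskip
Say that a set $S$ of at most $r$ cells is {\bf safe at $\theta$} if
\[
\prob_y[\,S\subseteq H_y\mbox{ and $y$ is $\theta$-bad}\,]\ \le\ 2^{-p}\ .
\]
For each $S$ that is safe at some value of $\varphi$, let $\theta_S$ be the least such value.
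Obtain $Y_t$ from $Y_{t-1}$ by deleting, for each of these $S$, all $\theta_S$-bad seeds $y$ with
$S\subseteq H_y$. There are at most $(mK+1)^r\le2^{3kr}$ sets $S$. The deleted seeds therefore have
probability at most $2^{3kr-p}\le2^{-2r}$.

Let $X_t$ consist of those $x\in X_{t-1}$ for which some $S\subseteq G_x$ is safe at $\varphi(x)$,
and let $S_t(x)$ be one such $S$. Condition (b) is clear. For (c), let $S=S_t(x)\subseteq H_y$ with
$y\in Y_t$. Then $y$ is not $\theta_S$-bad. Since $\theta_S\le\varphi(x)$, it is not
$\varphi(x)$-bad either, and Claim 1 applies. It remains to verify the first half of (a).

\medskip
\noindent
{\bf Claim 2:} {\em The set $E:=X_{t-1}\setminus X_t$ has probability at most $2^{-r}$.}

\medskip
Assume otherwise. For a set of cells $S$ put $E_S:=\{x\in E\ |\ S\subseteq G_x\}$. Call $S$
{\bf popular} if $|S|\le3r$ and
\[
\prob(E_S)\ \ge\ (2/K)^{|S|}\cdot\prob(E)\ .
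\]
The empty set is popular. By (\ref{spread}), a popular $S$ satisfies
$2^{|S|}\le1/\prob(E)<2^r$, so $|S|<r$. Fix a popular $S$ that is maximal under inclusion.
If $R$ is non-empty, disjoint from $S$ and of size at most $2r$, then $S\cup R$ is not popular, and so
\[
\prob(E_{S\cup R})\ <\ (2/K)^{|S|+|R|}\prob(E)\ \le\ (2/K)^{|R|}\prob(E_S)\ .
\]
Recall that $T(x')\subseteq G_{x'}$. Choosing $x'$ uniformly from $E_S$ and using (\ref{par}), we get
\[
\prob_{x'}[R\subseteq T(x')\setminus S]\ \le\ (2/K)^{|R|}\ \le\ (16rp)^{-|R|}\ .
\]
This holds for every $R$: it is trivial for $R=\emptyset$, and the left side is $0$ if $R$ meets $S$
or has more than $2r$ elements.

Apply Lemma \ref{covering} with $w=2r$ and $H=H_y$. With probability at least $1-2^{-p}$ there is
$x'\in E_S$ with $T(x')\setminus S\subseteq H_y$. Now take $x\in E_S$ with the largest value of
$\varphi$. If such an $x'$ exists and $S\subseteq H_y$, then $y$ is not $\varphi(x)$-bad.
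So $S$ is safe at $\varphi(x)$. As $S\subseteq G_x$, this puts $x$ in $X_t$, contrary to $x\in E$.

\medskip
This proves Claim 2 and completes the construction.
\end{proof}

\section{The hardness of $\tau$ and $\ttf$ for cutting planes}
\label{cp}

In a true computation of a selector, the gates of the top part depend on both seeds.
We avoid this by giving them the values that the formula claims they should have.

\begin{lemma}\label{cheat}
Consider a circuit that computes the $i$-th output in selector form. Give the gates of the
left and right parts their true values. Give the gates of the top part the values they would
have if all bits $v_{i,j}$ were equal to $b_i$.

Then every value depends on $x$ alone or on $y$ alone, and the output gate has value $b_i$.
Every gate is evaluated correctly from the values given to its inputs, except that the $j$-th
$\wedge$-gate of the top part is wrong when $(i,j)\in G_x\setminus H_y$.
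\end{lemma}

\begin{proof}
The $j$-th $\wedge$-gate gets the value $[\![a_i(x)=j]\!]\wedge b_i$, and the $\vee$-gates are
evaluated correctly from these values. So the top part depends only on $x$, and it outputs $b_i$.
The $j$-th $\wedge$-gate is wrong iff $a_i(x)=j$ and $v_{i,j}(y)\ne b_i$.
\end{proof}

\begin{theorem}\label{nw}
Let $f$ be the function from Section \ref{cc}, and let $A$ be a balanced $(k,\ell)$-design with
$\log\ell\le k\le\ell^{1/3}/4$. Then for every $b\notin Rng(\nw)$, every CP refutation of
$\tau(\nw)_b$ has at least
\[
2^{\lfloor\ell^{1/6}/(18\sqrt k)\rfloor}
\]
lines.
\end{theorem}

\begin{proof}
By Lemma \ref{nwsel} the generator is a $K$-selector, with $K>\ell^{1/3}/2$. Assign to the input
atoms the bits of the seeds, and to the gates of each copy of the circuit the values from
Lemma \ref{cheat}. The only clauses that can fail are those of the $j$-th $\wedge$-gate in the top
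part of the $i$-th copy, and they fail only if $(i,j)\in G_x\setminus H_y$. So the formula fits the
selector and $b$. If the exponent $r$ in the statement is positive then
$160kr^2\le\ell^{1/3}/2<K$, and Theorem \ref{main} applies.
\end{proof}

For example, take $\ell$ about $n^{1/3}$ and $m=2^{n^\delta}$, as in \cite{Kra-find}, with
$0<\delta<1/27$. The formulas then have size $2^{O(n^\delta)}$, while their refutations need
$2^{\Omega(n^{1/18-\delta/2})}$ lines. For CP and this particular $f$, we thus get unconditionally
the kind of lower bound that \cite{Kra-find} derives from its conjecture.

\begin{theorem}\label{tt}
There is $\epsilon>0$ such that the following holds for all sufficiently large $k$. For every
$F:\bits^k\rightarrow\bits$ and every $s$ with $k^7\le s\le2^k$, every CP refutation of
$\ttf(F,s)$ has at least $2^{\epsilon\sqrt s/k^3}$ lines.
\end{theorem}

\begin{proof}
Let $c\ge 1$ be the constant implicit in Lemma \ref{poly}, and let $K$ be the largest power of two
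with $cKk^5\le s$. Then $K\le m$ and $K=\Omega(s/k^5)=\Omega(k^2)$. Take the selector and the
circuit from that lemma. Extend the circuit to exactly $s$ gates by repeatedly copying the output,
and count the new gates to the top part. Put $b_i:=F(i)$.

Set the atoms $\mathsf{left}$, $\mathsf{right}$ and $\mathsf{op}$ so that they describe this circuit.
They are all constant, except that the four atoms $\mathsf{op}$ of a gate storing a bit of $x$ or
of $y$ are equal to that bit. For each $i$, set the atoms $\val_{i,h}$ of the input nodes to the bits
of $i$, and those of the gates as in Lemma \ref{cheat}.

Every atom now depends on one seed at most. A clause can be false only if it concerns the evaluation
of the $j$-th $\wedge$-gate of the top part on an input $i$, and then only if
$(i,j)\in G_x\setminus H_y$. Hence $\ttf(F,s)$ fits the selector and $b$. Apply Theorem \ref{main}
with
\[
r\ =\ \big\lfloor\sqrt{K/(160k)}\big\rfloor\ =\ \Omega(\sqrt s/k^3)\ . \qedhere
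\]
\end{proof}

\section{Sums of squares}
\label{squares}

As in \cite{AR}, we restrict $\ttf(F,s)$ to an expanding system of parity equations. This gives a
degree lower bound by the method of Grigoriev \cite{Gri} and Schoenebeck \cite{Sch}, which we
reproduce in Claim 2. To get a size lower bound we must also eliminate the terms that speak about
the computations on many inputs $i$.

For this the circuit will contain two copies of the computation of the parity. On each input one
copy is idle and carries a random bit, and a hash function stored in the circuit decides which.
The device is similar to the relativization of formulas in \cite{DR}.

\begin{theorem}\label{sos}
There is $\epsilon>0$ such that the following holds for all sufficiently large $k$. For every
$F:\bits^k\rightarrow\bits$ and every $s$ with $k^7\le s\le2^k$, every SoS refutation of
$\ttf(F,s)$ has size at least $2^{\epsilon\sqrt s/k}$.
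\end{theorem}

\begin{proof}
Let $q$ be a power of two with $k^2\le q\le m$, and let $J_i$ be the sets (\ref{design}).
We describe a circuit whose constant gates store an array $z$ of bits indexed by
$GF(q)\times GF(q)$, and two polynomials of degree less than $q$ over $GF(2^k)$.
On input $i$ it works in five stages.
\begin{enumerate}
\item It computes the first bits $\sigma_i$ and $\mu_i$ of the values of the two polynomials at $i$.
\item For each $a\in GF(q)$ it computes $\pi_i(a)$, all the bits $[\![\pi_i(a)=a']\!]$, and
\[
u_a\ :=\ \bigvee_{a'\in GF(q)}\big([\![\pi_i(a)=a']\!]\wedge z_{a,a'}\big)\ .
\]
\item It computes $u_a^0:=\neg\sigma_i\wedge u_a$ and $u_a^1:=\sigma_i\wedge u_a$, by one gate each.
\item For $\gamma=0,1$, a {\bf chain} of $q$ parity gates starts from $\mu_i$ and adds the bits
$u_a^\gamma$ one at a time.
\item One gate adds the ends of the two chains modulo $2$. Further gates copy the result.
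\end{enumerate}
All gates of chain $1-\sigma_i$ have the value $\mu_i$. The output is the parity of the entries of $z$
in $J_i$.

Stage 1 takes $O(qk^2)$ gates. Stage 2 takes $O(q+k\log q)$ gates for each $a$, because $\pi_i(a)$ is
linear in the bits of $i$. So $O(q^2)$ gates suffice in all. We can therefore choose
$q=\Omega(\sqrt s)$ in the stated range, and use copying gates to make the size exactly $s$. Put
\[
\ell:=q/2\ ,\qquad R:=\lfloor\ell/(2k)\rfloor\ ,\qquad D:=\lfloor R/48\rfloor\ .
\]
Then $1\le D\le q$ and $D=\Omega(\sqrt s/k)$. Suppose that there is a refutation (\ref{soseq}) of size
less than $(4/3)^D$.

Let the atoms $\mathsf{left}$, $\mathsf{right}$ and $\mathsf{op}$ describe this circuit. Give every atom
$\val_{i,h}$ its true value, except that the gates of stage 5 get the value $F(i)$. Once the two
polynomials are chosen, all atoms are functions of $z$. An atom $\val_{i,h}$ with $h$ in a chain is
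called a {\bf chain atom of $i$}, and depends only on the entries in $J_i$. Every other atom is
either constant or equal to one entry of $z$.

The only clauses that can fail are those for the first gate of stage 5 on some input $i$. For each
of them, $\overline C$ is either identically $0$ or the indicator of the event that the parity of $z$
on $J_i$ differs from $F(i)$.

\medskip
\noindent
{\bf Claim 1:} {\em We can choose the two polynomials, and fix all entries in $\ell$ of the $q$ columns
of $z$, so that every term used in the $h_C$ and $g_\nu$ becomes a function of at most $3D\ell$ of the
remaining entries.}

\medskip
Choose the polynomials at random. Then any $q$ of the pairs $(\sigma_i,\mu_i)$ are independent and
uniform. A literal on a chain atom of $i$ is identically false with probability at least $1/4$: it
suffices that its chain is chain $1-\sigma_i$ and that $\mu_i$ has the falsifying value. So a term with
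chain atoms of at least $D$ different inputs is identically $0$ with probability at least $1-(3/4)^D$.
By the union bound we can fix polynomials for which this happens to all such terms.

Next divide the columns into $\ell$ pairs. In each pair choose one column at random and fix its entries
to random bits. Consider a term whose non-chain atoms include entries from at least $D$ pairs. A literal
on an entry is falsified with probability $1/4$, independently for different pairs. So again we can make
all such terms identically $0$.

Any other term involves fewer than $D$ sets $J_i$, with $\ell$ free entries each, and fewer than $D$
pairs, with $2\ell$ free entries each. This proves the claim.

\medskip
From now on $J_i$ denotes the set of the $\ell$ free entries of the original set. For a set $T$ of free
entries let $\chi_T$ be $(-1)$ raised to their sum. Each $\overline C$ is now either $0$ or
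$(1-\eta_i\chi_{J_i})/2$ for some $i$, where the sign $\eta_i$ is determined by $F(i)$ and the fixed
entries. By Claim 1, all $h_C$ and $g_\nu$ lie in the space $V$ spanned by the $\chi_T$ with
$|T|\le3D\ell$.

\medskip
\noindent
{\bf Claim 2:} {\em There is a linear functional $\pe$ on the real functions of the free entries such
that $\pe\,1=1$ and, for all $g\in V$ and all $i$,
\[
\pe\,g^2\ge0\qquad\mbox{and}\qquad\pe\big[g\cdot(1-\eta_i\chi_{J_i})\big]=0\ .
\]}

For $I\subseteq[m]$ let $J(I)$ be the symmetric difference of the sets $J_i$, $i\in I$. If $|I|\le R$ then
each of these sets has at least $\ell-Rk\ge\ell/2$ elements that lie in no other, so $|J(I)|\ge|I|\ell/2$.

Call $T$ {\bf short} if $|T|\le R\ell/8$; all sets of size at most $6D\ell$ are short. Call $T$
{\bf derived} if it is short and $T=J(I)$ for some $I$ with $|I|\le R$. In that case $|I|\le R/4$. The set
$I$ is then unique, since the symmetric difference $I'$ of two such sets has $|I'|\le R/2$ and
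$J(I')=\emptyset$. Put $\pe\chi_T:=\prod_{i\in I}\eta_i$ if $T$ is derived, and $\pe\chi_T:=0$ otherwise.
In particular $\pe\,1=1$. The bound $|I|\le R/4$ also gives:
\begin{enumerate}
\item[($*$)] if $T$ and $T'$ are derived and $T\triangle T'$ is short, then $T\triangle T'$ is derived and
$\pe\chi_{T\triangle T'}=\pe\chi_T\cdot\pe\chi_{T'}$.
\end{enumerate}
Each $J_i$ is derived. If $|T|\le3D\ell$ then $T$ and $T\triangle J_i$ are both short, so by ($*$) either
both are derived or neither is. In both cases $\pe[\chi_T\chi_{J_i}]=\eta_i\pe\chi_T$. This yields the
equation in the claim.

For sets of size at most $3D\ell$ write $T\sim T'$ if $T\triangle T'$ is derived. By ($*$) this is an
equivalence relation. Choose a representative $T_0$ in each class, and put
$\zeta_T:=\pe\chi_{T\triangle T_0}$ for $T$ in that class. Then $\pe[\chi_T\chi_{T'}]$ equals
$\zeta_T\zeta_{T'}$ if $T\sim T'$, and $0$ otherwise. For $g=\sum_Tc_T\chi_T\in V$ we get
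\[
\pe\,g^2\ =\ \sum_{\mbox{\scriptsize classes }Q}\Big(\sum_{T\in Q}c_T\zeta_T\Big)^2\ \ge\ 0\ ,
\]
and the claim is proved.

\medskip
Applying $\pe$ to (\ref{soseq}) gives a non-negative number on the left and $-1$ on the right.
So the size is at least $(4/3)^D$.
\end{proof}

\section{Concluding remarks}
\label{remarks}

The proof of Theorem \ref{main} uses linearity only to write a line as $\varphi(x)+\psi(y)\ge0$, and
$\varphi,\psi$ may be arbitrary. It therefore gives the same lower bound for monotone real circuits,
in the sense of \cite{Pud}, that accept all the sets $G_x$ and reject all the sets $H_y$. Indeed, with a
gate $\Gamma$ associate the line $\Gamma(H_y)-\Gamma(G_x)\ge0$. The line of an input $e$ fails only if
$e\in G_x\setminus H_y$. The line of any other gate follows from those of its two predecessors, and the
line of the output is always false.

Theorem \ref{tt} is not sensitive to the way circuits are encoded. The basis may be replaced by
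$\wedge,\vee,\neg$ and constants. One may also add auxiliary atoms, as long as the formula still fits the
selector. The proof of Theorem \ref{sos}, as given, does use parity gates. In both theorems there remains
a gap between the exponent $\sqrt s$ and the exponent $s\log s$ of the trivial upper bound.

Razborov's conjecture for Extended Frege is not settled by any of this, and neither is the hypothesis of
\cite{Kra-find}. Theorem \ref{nw} concerns one function $f$, with one circuit for it, and its proof uses
no computational hardness of $f$. Independence of the outputs in small groups is all that it needs.
This is what makes the result unconditional. It also means that the argument can say nothing about
systems, such as Extended Frege, that are able to exploit the linear dependencies among larger groups
of these parities.

\end{document}
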